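\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[An explicit gap between Latt\`es maps]{The gap between Latt\`es maps up to a factor of two, and the Bogomolov--Fu--Tschinkel bound}
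\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the infimum of the mutual energy of two distinct Latt\`es maps over $\Qbar$, attached to multiplication by $2$, lies between $\frac1{16}\log 2$ and $\frac18\log 2$. We also bound the energy from below by an explicit affine function of the height of the $j$-invariants. As an application, two complex elliptic curves, presented as double covers of the line with different branch loci, have at most $210$ common images of torsion points.

The proof applies the arithmetic Hodge index theorem to a family of curves parametrized by one of the two elliptic curves, and uses the $2$-adic proximity of the points of order $2$ to the origin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{standard projection} of an elliptic curve $E$ is a morphism $\pi\colon E\to\P^1$ that identifies $\P^1$ with $E/\{\pm1\}$. F.~Bogomolov, H.~Fu and Yu.~Tschinkel \cite{BFT} conjectured a uniform bound for the number of common images of torsion points under two such projections with different branch loci. J.~Poineau proved this in \cite{Po}, with an unspecified constant. We obtain the following bound.

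\begin{theointro}[Corollary \ref{cor:BFT} below]\label{A}
Let $(E_a,\pi_a)$ and $(E_b,\pi_b)$ be elliptic curves over $\C$ with standard projections. If $\pi_a(E_a[2])\ne\pi_b(E_b[2])$, then
\[\sharp\big(\pi_a(E_a[\infty])\cap\pi_b(E_b[\infty])\big)\le 210.\]
\end{theointro}

Let $L_a$ be the Latt\`es map defined by $L_a\circ\pi_a=\pi_a\circ[2]$, and define $L_b$ likewise. The central result of \cite{Po} is that the mutual energy $\la L_a,L_b\ra$, also called the Arakelov--Zhang pairing, has a positive infimum $m_0$ over all pairs $L_a\neq L_b$ defined over $\Qbar$. Its proof relies on compactness and gives no value. We determine $m_0$ up to a factor of $2$. Throughout, we put
\[A=\pi_a(E_a[2]),\qquad B=\pi_b(E_b[2]),\qquad n=\sharp(A\setminus B)\in\{1,2,3,4\}.\]

\begin{theointro}[Theorem \ref{th:global} and Proposition \ref{prop:Bolza} below]\label{B}
For all $L_a\ne L_b$ over $\Qbar$, we have
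\[\la L_a,L_b\ra\ge\frac{\log2}{4n}.\]
Moreover,
\[\frac{\log 2}{16}\le m_0\le\frac{\log2}{8}.\]
\end{theointro}

Poineau also shows that the energy grows at least linearly with the height of the pair. The argument for Theorem \ref{B} gives an explicit inequality of this kind in terms of $j$-invariants.

\begin{theointro}[Theorem \ref{th:global} below]\label{C}
For all $L_a\ne L_b$ over $\Qbar$, we have
\[\la L_a,L_b\ra\ge\frac{\max\big(h(j(E_a)),h(j(E_b))\big)-3}{64\,n^2}.\]
\end{theointro}

We do not determine the exact value of $m_0$, nor the optimal bound in Theorem \ref{A}. The latter is at least $34$, by an example of H.~Fu and M.~Stoll \cite{FS}.

\subsection{Ingredients}
The energy is a weighted sum of local terms $\cE_v\ge0$, any one of which can be arbitrarily small. A lower bound therefore needs a global input. Ours is the nonnegativity of the N\'eron--Tate height on certain Jacobians, together with the semipositivity of the canonical metrics that compute this height in families. The rest is potential theory on complex and Berkovich curves.

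\subsection{Strategy of the proof of Theorem \ref{B}}
We keep the pair $(L_a,L_b)$ fixed and vary a point $T$ of $E_b$.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 1: an auxiliary function.}
The fibre product of $\pi_a$ and $\pi_b$ is a double cover of $E_b$. Its fibre product with its own translate by $T$ is a curve $C_T$ with two maps to $E_a$. These define a line bundle of degree $0$ on $C_T$. Its height splits into local functions $\psi_v(T)$, each bounded above in terms of $\cE_v$, whose sum is nonnegative when $T$ is a suitable torsion point.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 2: a logarithmic singularity.}
The curve $C_T$ breaks into two components at $T=0$. This forces $\psi_v$ to tend to $-\infty$ there, at least as fast as $\frac2n\log|T|_v$.

\medskip
\noindent$\blacktriangleright$ \textbf{Step 3: evaluation at the points of order $2$.}
The function $\psi_v$ is subharmonic up to a known term. Above $2$, points of order $2$ are close to the origin, so the singularity lowers the values of $\psi_v$ at these points by a definite amount. The energy has to make up for this loss.

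\subsection{Application to the conjecture of Bogomolov--Fu--Tschinkel}
As in \cite{DKY} and \cite{Po}, many common torsion points force the energy to be small. In place of the H\"older estimates of \cite{Gau}, we use an inequality of Faltings--Elkies type with small constants (Proposition \ref{prop:count}). Its error term grows as the elliptic curves degenerate. We absorb it place by place into the local inequalities of Step~3.

\subsection{Other approaches}
The case $n=1$ of the conjecture, and the idea of deducing it from a gap for the energy, are due to L.~DeMarco, H.~Krieger and H.~Ye \cite{DKY}. Other proofs of the general case follow from \cite{GGK} and \cite{DM1}. Uniformity has since been established for much larger classes of maps \cite{GY,JY,DM2}. To our knowledge, these works give no numerical value for either of our constants.

Explicit bounds under hypotheses on the reduction at given primes appear in \cite{BBH}. J.~Yu, X.~Yuan and S.~Zhou \cite{YYZ}, following the function field argument of \cite{LSW}, bound torsion packets on curves of genus $g$ by $3.2\cdot10^{11}g^{17/3}$. With $g=2$, this covers the case $n=1$.

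Several ideas used here have precedents. Lower bounds from vertical terms in the Hodge index theorem go back to S.-W.~Zhang \cite{Zh1}. The $p$-adic proximity of $p$-torsion points to the origin is exploited in \cite{AD} and \cite{Gal}, by transcendence methods. The quotient construction of Lemma \ref{lem:quotient} is taken from \cite{FS}. Smearing point charges to bound a discrete energy is classical, and is used in the adelic setting in \cite{FRL}.

\subsection{Organization of the text}
Section \ref{sec:energy} recalls the energy and the Hodge index theorem. Section \ref{sec:Lattes} carries out Step~1. Section \ref{sec:local} contains the local estimates of Steps 2 and 3. Theorems \ref{B} and \ref{C} are proved in Section \ref{sec:global}, and Theorem \ref{A} in Section \ref{sec:torsion}.

\subsection{Notation}
We work over a number field $K$, enlarged when needed. For a place $v$, the absolute value $|\cdot|_v$ extends the usual one of $\Q$, the field $\C_v$ is a completed algebraic closure of $K_v$, and $N_v=[K_v:\Q_v]/[K:\Q]$. The weights $N_v$ above a given place of $\Q$ add up to $1$. Local statements concern complex or Berkovich analytic spaces over $\C_v$. We write $h$ for the absolute logarithmic Weil height and $x_+=\max(x,0)$.

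\section{Mutual energy}\label{sec:energy}

\subsection{Local setting}
We refer to \cite{BR,Th} for potential theory on Berkovich curves. The Laplacian is normalized by $\Delta\log|z|=\delta_0$ on the affine line. The Dirichlet energy is $D(\phi)=-\int\phi\,\Delta\phi$. It equals $\frac1{2\pi}\int|\nabla\phi|^2$ at an archimedean place, and the integral of the squared slope at a finite place. For a measure $\rho$ of mass $0$ on each component of a smooth projective curve, put
\[\|\rho\|^2=\sup_\phi\Big(2\int\phi\,d\rho-D(\phi)\Big).\]
This is the energy of a potential of $\rho$, and $(\int\phi\,d\rho)^2\le D(\phi)\|\rho\|^2$. Pulling back by a finite morphism multiplies $D$ and $\|\cdot\|^2$ by the degree.

\subsection{Global setting}
We use integrable adelic line bundles \cite{Zh1}, written additively, with intersection numbers normalized by the $N_v$. We write $\cO(f)$ for the trivial bundle with $\|1\|_v=e^{-f_v}$. Its curvature at $v$ is $\Delta f_v$. We abbreviate the Deligne pairing $\la\bar M,\bar M\ra$ to $\la\bar M\ra^2$.

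\begin{theo}[Hodge index theorem]\label{th:Hodge}
\leavevmode
\begin{enumerate}
\item[(i)] Let $\bar M$ have degree $0$ on each geometric component of a smooth projective curve over $K$, and let $\alpha_v$ be its curvatures. Then $\bar M^2+\sum_vN_v\|\alpha_v\|^2\le0$.
\item[(ii)] Let $X\to S$ be a smooth projective family of geometrically connected curves of positive genus over a smooth curve. Let $\bar M$ have relative degree $0$, with curvature $\alpha_{v,s}$ on the fibre at $s\in S(\C_v)$. Then the metric of
\[-\la\bar M\ra^2-\cO\big(s\mapsto\|\alpha_{v,s}\|^2\big)\]
extends to a continuous semipositive metric on the analytification of $S$ at $v$.
\end{enumerate}
\end{theo}

In both statements, the correction term replaces the metric by one that is flat on the fibres. Part (i) is the theorem of Faltings and Hriljac \cite{Fa,Hr}: the left side is minus a N\'eron--Tate height. In (ii), the bundle is the pullback, by the section $[M]$, of twice the theta bundle of the relative Jacobian with its canonical metric. That metric is semipositive by Tate's limiting process. See \cite{MB} and \cite[Chapter 6]{YZ}.

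\section{Latt\`es morphisms}\label{sec:Lattes}

\subsection{Canonical measures}
Let $E$ be an elliptic curve and $v$ a place. If $E$ has good reduction over $\C_v$, put $\ell_v(E)=0$. Otherwise write $E=\C_v^*/q^{\Z}$ and define $\ell=\ell_v(E)$ by $|q|_v=e^{-2\ell}$. At an archimedean place we take $q=e^{2\pi i\tau}$ with $\tau$ in the standard fundamental domain, so that
\[\ell=\pi\operatorname{Im}\tau\ge\pi\sqrt3/2>2.72.\]

Let $m$ be the canonical probability measure of $E$. It is the Haar measure of $E(\C)$ or of the skeleton, which is a point or a circle of length $2\ell$. The N\'eron function $\lambda$ satisfies $\Delta\lambda=m-\delta_0$ and $\int\lambda\,dm=0$. It defines an adelic metric on $\cO(0)$. The resulting bundle $\bar\Theta$ has curvature $m$, satisfies $\bar\Theta^2=0$ and the parallelogram law, and gives height $0$ to torsion points. We write $\equiv$ for equality up to torsion and up to a constant adelic bundle of arithmetic degree $0$.

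The equilibrium measure of $L_a$ is $\mu_a=(\pi_a)_*m$. Put $\ell_a=\ell_v(E_a)$. At every finite place, $\mu_a$ is the uniform probability measure on a segment $I_a$ of length $\ell_a$, namely the quotient of the skeleton by $\pm1$. Let $\bar\cL_a$ be $\cO(1)$ with the canonical metric of $L_a$, and let $h_a$ be its height. Then $\pi_a^*\bar\cL_a\equiv2\bar\Theta$ and $\bar\cL_a^2=0$. As in \cite[Section 3]{Po},
\[\cE:=\la L_a,L_b\ra=\bar\cL_a\cdot\bar\cL_b=\sum_vN_v\cE_v,\qquad\cE_v=\tfrac12\|\mu_a-\mu_b\|^2.\]

\subsection{Common symmetries}
Translations by $E_a[2]$ induce a Klein four-group $G_a\subset\mathrm{PGL}_2$ acting simply transitively on $A$. Define $G_b$ likewise. We call the pair \emph{reduced} if $G_a\cap G_b=\{1\}$.

\begin{lemm}\label{lem:quotient}
Let $\sigma\ne1$ lie in $G_a\cap G_b$, and let $\beta\colon\P^1\to\P^1$ be the quotient by $\sigma$. There is a pair $(a',b')$, whose curves are $2$-isogenous to $E_a$ and $E_b$, such that
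\[n'=n/2,\qquad\cE'=2\cE,\qquad h_{a'}\circ\beta=2h_a,\qquad h_{b'}\circ\beta=2h_b.\]
Every pair with at least two common branch points arises as such a pair $(a',b')$.
\end{lemm}
\begin{proof}
Choose a coordinate with $\sigma(x)=-x$. Then $E_a$ has an equation $y^2=(x^2-s)(x^2-t)$, and $(x,y)\mapsto(x^2,xy)$ is an isogeny onto $y^2=x(x-s)(x-t)$. The same holds for $E_b$. This gives $n'=n/2$, and the construction can be reversed when two common branch points are put at $0$ and $\infty$. The other formulas follow from $\beta^*\bar\cL_{a'}\equiv2\bar\cL_a$ and $\beta^*\bar\cL_{b'}\equiv2\bar\cL_b$.
\end{proof}

\subsection{A family of curves}
Let $C$ be the normalization of $E_a\times_{\P^1}E_b$, with its double covers $p\colon C\to E_a$ and $\varpi\colon C\to E_b$. The branch locus of $\varpi$ is the set $\Sigma=\pi_b^{-1}(A\setminus B)$, which has $2n$ points. The deck involution $\iota$ of $\varpi$ satisfies $p\circ\iota=-p$.

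For $T\in E_b$, let $C_T$ be the normalization of
\[\{(c_1,c_2)\in C\times C:\ \varpi(c_2)=\varpi(c_1)+T\}.\]
It carries the map $\varpi_1=\varpi(c_1)$ to $E_b$, of degree $4$, and the maps $p_i=p(c_i)$ and $p_\pm=p_1\pm p_2$ to $E_a$. Put
\[\bar M_T=p_+^*\bar\Theta-p_-^*\bar\Theta,\qquad\alpha_T=p_+^*m-p_-^*m.\]
Both involutions $\iota\times1$ and $1\times\iota$ exchange $p_+^*m$ and $p_-^*m$.

Call $T$ \emph{balanced} if $M_T$ has degree $0$ on every component of $C_T$. Outside the finite set $Z=\Sigma-\Sigma$, the two double covers defining $C_T$ have disjoint branch loci. Hence over $E_b\setminus Z$ the $C_T$ form a smooth family of connected curves, and every such $T$ is balanced. For these $T$, the parallelogram law gives $\deg p_+=\deg p_-=8$.

\begin{lemm}\label{lem:balanced}
If the pair is reduced, the points of order $2$ of $E_b$ are balanced.
\end{lemm}
\begin{proof}
Let $T$ induce $\sigma\in G_b$. Each component of $C_T$ maps onto a component of the curve $\pi_a(P_2)=\sigma\pi_a(P_1)$ in $E_a^2$. If $\sigma A\ne A$, this curve is irreducible and stable under $P_2\mapsto-P_2$, so $P_1+P_2$ and $P_1-P_2$ have the same degree on it.

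If $\sigma A=A$, its components are graphs $P_2=\pm\zeta P_1+P_0$, where $\zeta$ is an automorphism with $\zeta^2=\pm1$. Since $\sigma\notin G_a$, we have $\zeta^2=-1$. Then $1+\zeta$ and $1-\zeta$ both have degree $2$.
\end{proof}

Write $\bar H=\pi_b^*\bar\cL_a=2\bar\Theta+\cO(u)$ on $E_b$. At the place $v$ we have $\Delta u=\pi_b^*(\mu_a-\mu_b)$ and $D(u)=4\cE_v$. We denote by $u_T$, $\bar H_T$ and $\bar\Theta_T$ the pullbacks under translation by $T$. For balanced $T\in E_b(\C_v)$, define
\[e_v(T)=\tfrac14D(u-u_T),\qquad r_v(T)=\tfrac1{16}\|\alpha_T\|^2,\qquad\psi_v(T)=e_v(T)-r_v(T).\]

\begin{prop}\label{prop:psi}
\leavevmode
\begin{enumerate}
\item[(i)] If $T\in E_b(K)$ is a balanced torsion point, then $\sum_vN_v\psi_v(T)\ge0$.
\item[(ii)] The function $\psi_v$ extends continuously to the analytification of $E_b\setminus Z$, where it satisfies $\Delta\psi_v\ge-2m$.
\end{enumerate}
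\end{prop}
\begin{proof}
The following computation is valid both for a single balanced $T$ and in the family over $E_b\setminus Z$. The parallelogram law gives
\[p_+^*\bar\Theta+p_-^*\bar\Theta\equiv2p_1^*\bar\Theta+2p_2^*\bar\Theta\equiv\varpi_1^*(\bar H+\bar H_T).\]
By the projection formula, the self-pairings of $p_\pm^*\bar\Theta$, $\bar H$ and $\bar H_T$ are $\equiv0$. Therefore
\[\la\bar M_T\ra^2\equiv-4\la\bar H+\bar H_T\ra^2\equiv4\la\bar H-\bar H_T\ra^2.\]
Now $\bar H-\bar H_T=2(\bar\Theta-\bar\Theta_T)+\cO(u-u_T)$. The bundle $\bar\Theta-\bar\Theta_T$ is flat, with self-pairing $\equiv-2\bar\Theta|_T$. It follows that
\[-\la\bar M_T\ra^2-\cO(\|\alpha_T\|^2)\equiv32\,\bar\Theta|_T+\cO(16\,\psi(T)).\]
Both assertions now follow from Theorem \ref{th:Hodge}.
\end{proof}

\section{Local estimates}\label{sec:local}

We fix a place $v$. Near any point of $E_b$, we use the translate $z$ of the elliptic logarithm as a coordinate, and we measure small radii with it.

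\subsection{An upper bound}
Let $\Gamma$ be the compact group $E_b(\C)$ if $v$ is archimedean, and the skeleton of $E_b$ otherwise. We view functions on $\Gamma$ as functions on $E_b$ through the retraction.

\begin{lemm}\label{lem:majorant}
There is a continuous function $\bar e$ on $\Gamma$ with $e_v\le\bar e$ and
\begin{equation}\label{eq:three}
\bar e(S)+\bar e(S+T)+\bar e(T)\le8\cE_v\qquad(S\in\Gamma,\ T\in E_b[2]).
\end{equation}
\end{lemm}
\begin{proof}
We have $e_v(T)=2\cE_v-\frac12D(u,u_T)$, where $D(\cdot,\cdot)$ is the bilinear form attached to $D$. At an archimedean place, put $\kappa(T)=\frac12D(u,u_T)$.

At a finite place, $D(u,u_T)$ is the integral of a product of slopes, and we let $2\kappa(T)$ be the contribution of the skeleton. On each disc of the complement of the skeleton, $u$ and $u_T$ are subharmonic. They are thus both nonincreasing away from the skeleton, and the remaining contribution is nonnegative.

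In both cases $e_v\le\bar e:=2\cE_v-\kappa$. The function $\kappa$ is an autocorrelation, hence a continuous real positive definite function on $\Gamma$, and $\kappa(0)\le2\cE_v$. For a character $\chi$ of $\Gamma$ we have $\chi(T)=\pm1$, so
\[\operatorname{Re}\big(\chi(S)+\chi(S+T)+\chi(T)\big)\ge-1.\]
Expanding $\kappa$ in characters gives $\kappa(S)+\kappa(S+T)+\kappa(T)\ge-\kappa(0)$, which implies \eqref{eq:three}.
\end{proof}

In particular $\psi_v$ is bounded above. Its restriction to $E_b\setminus Z$ therefore has an upper semicontinuous extension $\psi_v^*$ to the whole analytic curve, with $\psi_v^*\le\bar e$ and $\Delta\psi^*_v\ge-2m$.

\subsection{The singular fibres}

\begin{lemm}\label{lem:pole}
We have $\Delta\psi_v^*\ge\frac2n\delta_0-2m$.
\end{lemm}
\begin{proof}
It suffices to show that $r_v(T)\ge(\frac2n-o(1))\log(1/|T|)$ as $T\to0$.

There is a constant $c\ge2$ with the following property. For small $T$, let $\Omega$ be the complement of the closed discs of radius $c|T|$ around the points of $\Sigma$. Then translation by $T$ lifts to a map $\varpi^{-1}(\Omega)\to C$ close to the identity. Indeed, near $\Sigma$ the cover is given by $\sqrt z$ and the series $\sqrt{1+T/z}$ converges; elsewhere one uses the inverse function theorem. Hence $\varpi_1^{-1}(\Omega)$ is the disjoint union of the graph $X_+$ of this lift and of $X_-=(1\times\iota)X_+$.

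Fix a small $\eps>0$ and put $t=\log\big(\eps/(c|T|)\big)$. Let $\chi$ be the function on $E_b$ that equals $0$ outside $\Omega$, equals $\log\big(|z|/(c|T|)\big)$ on the $2n$ annuli $c|T|<|z|<\eps$, and equals $t$ elsewhere. Let $\phi=\pm\chi\circ\varpi_1$ on $X_\pm$, extended by $0$. Then $D(\phi)=4D(\chi)=8nt$.

On the part of $X_+$ where $\phi=t$, the map $p_+$ converges uniformly to $2p$ as $T\to0$. The maps $p_+\colon C_T\to E_a$ and $2p\colon C\to E_a$ both have degree $8$. So the mass $\eta$ of $p_+^*m$ outside this part tends to $0$ when we let $T\to0$ and then $\eps\to0$. By symmetry,
\[\int\phi\,d\alpha_T=2\int\phi\,d(p_+^*m)\ge(16-4\eta)t.\]
Thus $16\,r_v(T)\ge(16-4\eta)^2\,t/(8n)$, which gives the claim.
\end{proof}

A point of order $2$ may belong to $Z$. The next lemma deals with this case.

\begin{lemm}\label{lem:special}
If $T_0\in Z$ is balanced, then $\psi_v(T_0)\le\psi_v^*(T_0)$.
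\end{lemm}
\begin{proof}
Since $e_v$ is continuous, it suffices to prove $\limsup_{T\to T_0}\|\alpha_T\|\le\|\alpha_{T_0}\|$. We may assume $\alpha_T\ne0$. Choose $\phi_T$ on $C_T$, odd under $\iota\times1$ and $1\times\iota$, with
\[D(\phi_T)=1,\qquad\int\phi_T\,d\alpha_T=\|\alpha_T\|.\]
Put $\Sigma_0=\Sigma\cup(\Sigma-T_0)$. We transplant $\phi_T$ to $C_{T_0}$.

Suppose that $v$ is finite. Remove from $E_b$ open discs of a small fixed radius around $\Sigma_0$. Their preimages in $C_{T_0}$ are unions of open discs. For $T$ close to $T_0$, neither $\alpha_T$ nor $\alpha_{T_0}$ has mass above the removed discs. Over the complement, $C_T$ and $C_{T_0}$ are isomorphic covers. Their maps $p_\pm$ are uniformly close there, so the two measures coincide. Extend $\phi_T$ from this part to $C_{T_0}$ by a constant on each disc. This preserves the integral and does not increase the energy. Hence $\|\alpha_T\|\le\|\alpha_{T_0}\|$.

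Suppose that $v$ is archimedean, and put $\eps=|T-T_0|$. The two covers agree outside the discs of radius $2\eps$ around $\Sigma_0$. By the pigeonhole principle, there is $\rho\in[2\eps,\sqrt\eps]$ such that $\phi_T$ has energy $o(1)$ above the annuli $\rho<|z|<2\rho$ around $\Sigma_0$. Extending harmonically above the discs of radius $\rho$, we get a function $\tilde\phi$ on $C_{T_0}$ with $D(\tilde\phi)\le1+o(1)$.

The function $|\phi_T|$ descends to $E_b$. By monodromy, it has a zero on every circle of radius less than $\eps$ centred at a point of $\Sigma$. The energy bound then shows that it is $O(1)$ on one such circle of radius at least $\eps/2$. Consequently its mean on $E_b$ is $O(|\log\eps|^{1/2})$. By Sobolev's inequality, the same bound holds for the $L^3$ norms of $\phi_T$ and $\tilde\phi$ with respect to $\varpi_1^*m$.

The density of $\alpha_T$ above $Q\in E_b$ is a constant multiple of $\operatorname{Re}\big(\gamma(Q)\overline{\gamma(Q+T)}\big)$. Here $\gamma$ is the two-valued ratio of the invariant differentials of $E_a$ and $E_b$, whose singularities are of type $z^{-1/2}$. So the two densities above the discs, and their difference elsewhere, have $L^{3/2}$ norm $O(\eps^{1/12})$. H\"older's inequality gives $\int\tilde\phi\,d\alpha_{T_0}=\|\alpha_T\|+o(1)$, and the lemma follows.
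\end{proof}

\subsection{The points of order two}
For the rest of this section the pair is reduced. Let $T_1,T_2,T_3$ be the points of order $2$ of $E_b$, and put
\[\Lambda_v=8\cE_v-\sum_{i=1}^3\psi_v(T_i).\]
Lemma \ref{lem:balanced}, Proposition \ref{prop:psi} and Lemma \ref{lem:majorant} give
\begin{equation}\label{eq:Lambda}
8\cE\ge\sum_vN_v\Lambda_v,\qquad8\cE_v\ge\sum_ie_v(T_i),\qquad\Lambda_v\ge\sum_ir_v(T_i)\ge0.
\end{equation}

\begin{prop}\label{prop:key}
For every place $v$ and every integer $k\ge n$, we have
\[\Lambda_v\ge\frac{\ell_b}{4k^2}-\frac2k\log|2|_v.\]
\end{prop}
\begin{proof}
Let $V\ge0$ be the Green function, with pole $T_i$, of a disc or an annulus containing $T_i$, extended by $0$. Let $\nu$ be the corresponding harmonic measure. The Poisson--Jensen formula and Lemmas \ref{lem:pole} and \ref{lem:special} give
\begin{equation}\label{eq:PJ}
\psi_v(T_i)\le\psi_v^*(T_i)\le\int\bar e\,d\nu-\frac2kV(0)+2\int V\,dm,
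\end{equation}
where $0$ is the origin of $E_b$.

Suppose that $E_b$ has good reduction. Take the residue disc of $T_i$, so that $V=\lambda(\cdot-T_i)$ and $\nu=m$. Letting $P\to0$ in the relation $\lambda(2P)=\sum_{T\in E_b[2]}\lambda(P+T)$ gives $\sum_i\lambda(T_i)=-\log|2|_v$. We conclude by summing \eqref{eq:PJ} over $i$ and using \eqref{eq:three}.

Otherwise write $E_b=\C_v^*/q^\Z$, with multiplicative coordinate $x$, and number the points so that $T_1$ is $x=-1$. Put $w=\ell_b/(2k)$. Let $V$ be the Green function of the annulus $\big|\log|x|\big|<w$ with pole $-1$. Its mean over the circle $\log|x|=s$, or its value at that point of the skeleton, is $\frac12(w-|s|)$. Hence $\int V\,dm=w^2/(4\ell_b)$.

We claim that the value of $V$ at the origin $x=1$ is at least $\frac w2-\log|2|_v$. At a finite place, $V=\frac w2+\frac12\log|x|-\log|x+1|$ and equality holds. At an archimedean place, Fourier expansion gives the value
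\[\frac w2+\sum_{j\ge1}(-1)^j\frac{\tanh jw}{j}=\frac w2-\log2+\sum_{j\ge1}(-1)^{j+1}\frac{1-\tanh jw}{j}.\]
The last series is alternating with decreasing terms, so it is nonnegative.

Apply \eqref{eq:PJ} to $T_1$ with this annulus, and to $T_2=T_1+T_3$ with its translate by $T_3$. In the second inequality, drop the nonpositive middle term. Together with $\psi_v(T_3)\le\bar e(T_3)$, this gives
\[\sum_i\psi_v(T_i)\le\int\big(\bar e(S)+\bar e(S+T_3)+\bar e(T_3)\big)\,d\nu(S)-\frac wk+\frac2k\log|2|_v+\frac{w^2}{\ell_b}.\]
The integral is at most $8\cE_v$ by \eqref{eq:three}, and $w/k-w^2/\ell_b=\ell_b/(4k^2)$.
\end{proof}

\subsection{Cylinder against cylinder}
The estimates of this subsection are needed only for Theorem \ref{A}.

\begin{lemm}\label{lem:arm}
If $f$ is absolutely continuous on $[0,l]$ and $f'\ge f$, then $\int_0^l(t-f(t))^2dt\ge\frac13(l-2)_+^3$.
\end{lemm}
\begin{proof}
Assume $l>2$, and choose $t_0\in(1,2)$ with $(t_0-1)e^{-t_0}=(l-1)e^{-l}$. Put $y(t)=t-2(l-1)e^{t-l}$. The function
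\[Y(t)=\int_t^le^sy(s)\,ds=e^{2t}\big((l-1)e^{-l}-(t-1)e^{-t}\big)\]
is nonpositive on $[t_0,l]$ and vanishes at both ends. Integrating over this interval, we find $\int fy=\int Y\,(e^{-t}f)'\le0$ and $\int y^2=\int ty$. Therefore
\[\int(t-f)^2\ge2\int(t-f)y-\int y^2\ge\int ty=\frac{(l-2)^3-(t_0-2)^3}3\ge\frac{(l-2)^3}3.\qedhere\]
\end{proof}

\begin{prop}\label{prop:cylinder}
Let $v$ be archimedean with $\ell:=\ell_a\ge5$, and let $T\in E_b$ have order $2$. There is $l_0\ge0$ such that
\[e_v(T)\ge\frac{(\ell-4-l_0)_+^3}{24\,\ell^2},\qquad r_v(T)\ge\frac{l_0^3}{6\,\ell^2}.\]
\end{prop}
\begin{proof}
Let $\sigma\in G_b$ be induced by $T$, and put $\mu'=\sigma^*\mu_a$. Since $\sigma$ preserves $\mu_b$, we have $2e_v(T)=\|\mu_a-\mu'\|^2$.

Write $E_a=\C^*/q^\Z$, with coordinate $x=e^w$ and $w=s+i\theta$. The projection $\pi_a$ identifies the cylinder $0<s<\ell$ with the complement of two arcs in $\P^1(\C)$. The function $s$ extends continuously to $\P^1(\C)$, and $\mu_a=ds\,d\theta/(2\pi\ell)$. Put $f(t)=\ell\,\mu'(s\le t)$. Testing against functions of $s$ gives
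\begin{equation}\label{eq:radial}
2e_v(T)\ge\ell^{-2}\int_0^\ell(t-f(t))^2dt.
\end{equation}

Let $s_1\le s_2\le s_3\le s_4$ be the values of $s$ on $\sigma A$. The measure $\mu'$ is the area form of a flat metric with cone angle $\pi$ at the points of $\sigma A$. For $t<s_2$, the disc $\{s\le t\}$ contains at most one cone point. Lift it to the universal cover of the torus. The plane isoperimetric inequality shows that the squared length of its boundary is at least $2\pi f(t)/\ell$. By Cauchy--Schwarz, this squared length is at most $2\pi f'(t)/\ell$. The same argument applies at the other end, so
\begin{equation}\label{eq:growth}
f'\ge f\ \text{ on }(0,s_2),\qquad f'\ge\ell-f\ \text{ on }(s_3,\ell).
\end{equation}
Apply Lemma \ref{lem:arm} at both ends. By \eqref{eq:radial} and convexity, the first inequality holds with $l_0=s_3-s_2$. If $s_2=s_3$, we are done.

On the annulus $s_2<s<s_3$, the pullback of $dx/x$ by $\sigma$ has a single-valued holomorphic branch $\gamma(w)\,dw$, and $\mu'=|\gamma|^2\mu_a$. The core circle has two points of $\sigma A$ on each side, so it lifts to an essential loop on the torus. The mean $\gamma_0$ of $\gamma$ on this circle is thus a nonzero element of $\Z+\tau\Z$. Also $f'\ge|\gamma_0|^2$ on $(s_2,s_3)$.

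Suppose that $\gamma_0\notin\Z$. Then $f'\ge\ell^2/\pi^2\ge\ell/2$ on $(s_2,s_3)$. Let $t^*$ be the point of $[s_2,s_3]$ nearest to the solution of $f=\ell/2$. Then \eqref{eq:growth} remains true with both $s_2$ and $s_3$ replaced by $t^*$, and the proposition holds with $l_0=0$.

Suppose that $\gamma_0\in\Z$, and keep $l_0=s_3-s_2$. The map $C_T\to\P^1$ has degree $8$. Above the annulus we have $p_1^*(dx/x)=\pm dw$ and $p_2^*(dx/x)=\pm\gamma\,dw$. Let $\epsilon$ be the locally constant product of the two signs, so that
\[\alpha_T=\frac{\epsilon\operatorname{Re}\gamma}{\pi\ell}\,ds\,d\theta.\]
For $\phi=\epsilon\,(s-s_2)(s_3-s)$, extended by $0$, we get $\int\phi\,d\alpha_T=8\gamma_0l_0^3/(3\ell)$ and $D(\phi)=8l_0^3/3$. Hence $16\,r_v(T)\ge8l_0^3/(3\ell^2)$.
\end{proof}

\section{Bounds for the global mutual energy}\label{sec:global}

\begin{theo}\label{th:global}
For all $L_a\neq L_b$ over $\Qbar$, we have
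\[\cE\ge\frac{\log2}{4n}\qquad\text{and}\qquad\cE\ge\frac1{32n^2}\sum_vN_v\,\ell_v(E_b)\ge\frac{h(j(E_b))-3}{64n^2}.\]
\end{theo}
\begin{proof}
Suppose first that the pair is reduced, so that $8\cE\ge\sum_vN_v\Lambda_v$. Use Proposition \ref{prop:key} with $k=n$ at the places above $2$, and $\Lambda_v\ge0$ elsewhere. This gives $8\cE\ge\frac2n\log2$. Using the proposition at all places, together with the product formula, gives the second inequality.

If the pair is not reduced, we argue by induction on $n$ with Lemma \ref{lem:quotient}. The product $n\cE$ is unchanged by the quotient, and $n^2\cE$ is divided by $2$. A $2$-isogeny divides $\ell_v$ by at most $2$, so both inequalities follow.

For the last inequality, note that $\log^+|j|_v=2\ell_v$ at finite places. At the other places, the usual estimate on the fundamental domain gives $|j|_v\le e^{2\ell_v}+2079\le e^{2\ell_v+3}$.
\end{proof}

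Since $n$ is symmetric in $a$ and $b$, this proves Theorem \ref{C}. The following example completes the proof of Theorem \ref{B}.

\begin{prop}\label{prop:Bolza}
There is a pair $L_a\ne L_b$ over $\Qbar$ with $\la L_a,L_b\ra\le\frac18\log2$.
\end{prop}
\begin{proof}
Put $f(t)=(t+1)(t^2-6t+1)$. Consider $E_a\colon y^2=f(t)$ and $E_b\colon y^2=tf(t)$, projected to the $t$-line. Here $n=1$, so the construction of Lemma \ref{lem:quotient} can be reversed twice. It therefore suffices to show that this pair has $\cE\le\frac12\log2$.

The curve $C\colon y^2=f(x^2)$ is the Bolza curve, branched over the vertices of a regular octahedron. It also has the equations $y^2=x^5-x$ and $y^2=1+5\sqrt2\,x^3-x^6$. Let $\hat\omega^2$ be the self-intersection of its admissible dualizing sheaf. We use two known formulas, valid for every curve of genus $2$.
\begin{itemize}
\item Embed $C$ in its Jacobian by a Weierstrass point. A canonically metrized symmetric theta bundle has self-intersection $\hat\omega^2/2$ on $C$ \cite{Zh1,dJ}.
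\item We have $\hat\omega^2=\frac25\sum_vN_v\varphi_v$ \cite[\S1.3]{Zh2}. Here $\varphi_v=0$ for good reduction, and $\varphi_v=l$ when the reduction graph consists of two vertices of genus $1$ joined by an edge of length $l$ \cite[\S1.4]{Zh2}. At an archimedean place, $\varphi_v$ is twice the trace of the quadratic form
\[(H_{jk})\longmapsto\Big\|\sum_{j,k}H_{jk}\,\tfrac i2\,\omega_j\wedge\bar\omega_k\Big\|^2\]
on traceless Hermitian matrices with the Hilbert--Schmidt norm, where $\omega_1,\omega_2$ is an orthonormal basis of holomorphic differentials.
\end{itemize}

The isogeny from the Jacobian to $E_a\times E_b$ pulls the product polarization back to twice the principal one. The corresponding bundle on $C$ is $\frac12t^*(\bar\cL_a+\bar\cL_b)$, where $t$ has degree $4$. Its self-intersection is $2\cE$, so the first formula gives $\cE=\hat\omega^2$.

At an archimedean place, the automorphisms of $C$ act on traceless Hermitian matrices through the octahedral group, hence irreducibly. The quadratic form is therefore scalar. Take $\omega_1$ and $\omega_2$ from $E_a$ and $E_b$. The value of the form at $\operatorname{diag}(1,-1)/\sqrt2$ is $\frac12\|\frac14t^*(\mu_a-\mu_b)\|^2=\frac14\cE_v$. Thus $\varphi_v=\frac32\cE_v$.

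The model $y^2=x^5-x$ has good reduction at odd places. Above $2$, substitute $x=\sqrt2X$ and $y=1+2Y$ in the last model. This gives $Y^2+Y=5X^3-2X^6$, whose reduction has genus $1$. Using the symmetry $x\mapsto-1/x$, we obtain two vertices of genus $1$. They lie above the Gauss points of radii $2^{-1/2}$ and $2^{1/2}$, which are at distance $\log2$. The hyperelliptic involution fixes both vertices, hence the edge between them. That edge is thus mapped with local degree $2$, and $\varphi_v=\frac12\log2$.

Altogether $\cE\le\frac25\big(\frac32\cE+\frac12\log2\big)$, that is, $\cE\le\frac12\log2$.
\end{proof}

\begin{rema}
This example is probably not minimal. For the branch sets $\{\infty,\pm1,\zeta\}$ and $\{\infty,\pm1,-\zeta\}$ with $\zeta=e^{i\pi/6}$, a numerical evaluation of the series of \cite{Pi} for $\varphi$ suggests $\cE\approx0.231$. This would give $m_0\le0.058$. We have not certified this computation and do not use it.
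\end{rema}

\section{Common torsion points}\label{sec:torsion}

\subsection{The energy of a finite set}
The Green kernel of $\mu_a$, normalized to have mean $0$, is
\[g_a(\pi_a(P),\pi_a(Q))=\lambda(P-Q)+\lambda(P+Q).\]
For $x\ne y$ in $\P^1(K)$, the parallelogram law gives $\sum_vN_v\,g_a(x,y)=h_a(x)+h_a(y)$. For a set $F\subset\P^1(K)$ with $N$ elements, put
\[S_v=\frac1N\sum_{x\ne y\in F}\big(g_a(x,y)+g_b(x,y)\big),\]
the sum being over ordered pairs. Then
\begin{equation}\label{eq:heights}
\sum_vN_vS_v=\frac{2(N-1)}N\sum_{x\in F}\big(h_a(x)+h_b(x)\big).
\end{equation}

\begin{prop}\label{prop:count}
Let $N\ge7$. Define
\[\beta_v(\ell)=\begin{cases}\big(1+\frac5N\big)\frac\ell3&\text{if $v$ is finite},\\[2pt]
\big(1+\frac5N\big)\frac\ell3-\log\ell+\big(1+\frac4N\big)\log N+1.712&\text{if $v$ is archimedean}.\end{cases}\]
Then
\[S_v\ge\Big(N-2-\frac4N\Big)\cE_v-\frac{\beta_v(\ell_a)+\beta_v(\ell_b)}2.\]
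\end{prop}

Put $\mu=\frac12(\mu_a+\mu_b)$. The normalized Green kernel of $\mu$ is $g=\frac12(g_a+g_b-\cE_v)$, so that
\begin{equation}\label{eq:Sv}
S_v=(N-1)\cE_v+\frac2N\sum_{x\ne y}g(x,y).
\end{equation}
At archimedean places, we smear the points of $F$ as follows.

\begin{lemm}\label{lem:smear}
Let $v$ be archimedean and $x\in\P^1(\C)$. There is a function $V_x\ge0$ such that $\rho_x=\delta_x+\Delta V_x$ is a probability measure $f_x\,\mu$ with
\[f_x\le4N,\qquad\int\log f_x\,d\rho_x=\log4N-1+\frac1N,\qquad\int V_x\,d\mu\le\frac1{4N}+\frac{\ell_a+\ell_b}{8N^2}.\]
\end{lemm}
\begin{proof}
For $0<\xi\le\frac14$, let $V^\xi$ be the least nonnegative function with $\delta_x+\Delta V^\xi\le\mu/\xi$. This is the obstacle problem of partial balayage \cite{GR,KS}. Since $\mu$ has a density in $L^{3/2}$, the solution is continuous off $x$ and
\[\delta_x+\Delta V^\xi=\xi^{-1}\mu|_{\{V^\xi>0\}}.\]
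The sets $\{V^\xi>0\}$ increase with $\xi$ and have $\mu$-measure $\xi$.

For $t>0$, let $y_a(t)$, $y_b(t)$ and $y(t)$ be the measures of $\{V^\xi>t\}$ for $\mu_a$, $\mu_b$ and $\mu$. Note that $y_a\le2y\le\frac12$. The flux of $V^\xi$ through the boundary of this set is $2\pi(1-y/\xi)$.

In a flat torus, a region of area $\mathcal A$ at most half the total has perimeter at least the minimum of $\sqrt{4\pi\mathcal A}$ and twice the systole \cite{HHM}. Lifting to $E_a$, we see that our boundary has squared length at least $2\pi\min(y_a,1/\ell_a)$ in the flat metric of area form $\mu_a$. By the coarea formula and Cauchy--Schwarz, for almost every $t$,
\[(1-y/\xi)(-y_a')\ge\min(y_a,1/\ell_a)\ge\frac{y_a}{1+2(\ell_a+\ell_b)y}.\]
Averaging with the same inequality for $b$ gives
\[\int V^\xi d\mu=\int_0^\infty y\,dt\le\int_0^\xi\big(1+2(\ell_a+\ell_b)y\big)\Big(1-\frac y\xi\Big)dy=\frac\xi2+\frac{(\ell_a+\ell_b)\xi^2}3.\]

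Now put $k(\xi)=4N(1-4\xi)^{N-1}$. Let $V_x$ be the average of the $V^\xi$ for the probability measure $-\xi k'(\xi)\,d\xi$ on $[0,\frac14]$. The first two moments of this measure are at most $1/(2N)$ and $3/(8N^2)$, which gives the last assertion. The sets $\{V^\xi>0\}$ are nested, so the positive values of $f_x$ are distributed under $\mu$ as those of $k$ are under $d\xi$. This gives the first two assertions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
\emph{Finite places.} Consider the finite tree spanned by $F$, $I_a$ and $I_b$. At each interior point of an edge, choose one of the two sides. Let $p_a$, $p_b$ and $p$ be its masses for $\mu_a$, $\mu_b$ and $\mu$, and let $1_x$ indicate whether it contains $x$. Then $g(x,y)$ is the integral of $(1_x-p)(1_y-p)$ with respect to length. With $z=\sum_{x\in F}(1_x-p)$, we have
\[\sum_{x\ne y}(1_x-p)(1_y-p)=z^2-(1-2p)z-Np(1-p).\]
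The quantity $z^2-(1-2p)z$ is always at least $-\frac14$. Outside $I_a\cup I_b$ it is nonnegative, because there either $p=\frac12$, or $p\in\{0,1\}$ and $z$ is an integer. Moreover,
\[\int p(1-p)=\frac12\int p_a(1-p_a)+\frac12\int p_b(1-p_b)+\frac14\int(p_a-p_b)^2=\frac{\ell_a+\ell_b}{12}+\frac{\cE_v}2.\]
By \eqref{eq:Sv}, $S_v\ge(N-2)\cE_v-(1+\frac3N)(\ell_a+\ell_b)/6$, which suffices.

\medskip
\emph{Archimedean places.} Put $\rho=\sum_{x\in F}\rho_x$. We have
\[\int g(\cdot,y)\,d\rho_x=g(x,y)-V_x(y)+\int V_x\,d\mu\le g(x,y)+\int V_x\,d\mu.\]
Using this in both variables and summing, we obtain from Lemma \ref{lem:smear}
\begin{equation}\label{eq:Onsager}
\sum_{x\ne y}g(x,y)\ge\|\rho-N\mu\|^2-\sum_x\iint g\,d\rho_x\,d\rho_x-\frac N2-\frac{\ell_a+\ell_b}4.
\end{equation}

Choose a coordinate with $\infty\notin A\cup B\cup F$. Let $\varrho_a$, $\varrho_b$ and $\varrho$ be the Lebesgue densities of $\mu_a$, $\mu_b$ and $\mu$. Write $g_a(x,y)=-\log|x-y|+U_a(x)+U_a(y)$, and similarly for $b$. Put
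\[R=\tfrac12\log\varrho+U_a+U_b-\tfrac12\cE_v,\qquad R_a=\tfrac12\log\varrho_a+2U_a,\qquad R_b=\tfrac12\log\varrho_b+2U_b.\]
The logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL} states that
\[-2\iint\log|x-y|\,f(x)f(y)\le\int f\log f+1+\log\pi\]
for a probability density $f$ on $\C$ with finite entropy and logarithmic moment. For $f=f_x\varrho$, it gives
\begin{equation}\label{eq:HLS}
\iint g\,d\rho_x\,d\rho_x\le\frac12\log(4\pi N)+\frac1{2N}+\int R\,d\rho_x.
\end{equation}
It remains to bound $\int R\,d\rho$.

Let $\zeta$ be a flat coordinate giving area $1$ to $E_a$. Near the origin, $\lambda=-\log|\zeta|+c_a+o(1)$, where
\begin{equation}\label{eq:Robin}
c_a=-\log\big(2\pi\sqrt{\operatorname{Im}\tau}\,|\eta(\tau)|^2\big)\le\frac{\ell_a}6-\frac12\log(4\pi\ell_a)+0.009.
\end{equation}
Here $\eta$ is Dedekind's function, and we used $|q|\le e^{-\pi\sqrt3}$. We have $\varrho_a=2|d\zeta/dx|^2$. Letting $Q\to P$ in the formula for $g_a$ therefore gives
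\[R_a(\pi_a(P))=c_a+\tfrac12\log2+\lambda(2P).\]
Also $\int(U_a+U_b)\,d\mu=\int U_a\,d\mu_a+\int U_b\,d\mu_b+\cE_v$. By the convexity of $t\log t$,
\begin{equation}\label{eq:meanR}
\int R\,d\mu\le\tfrac12(c_a+c_b+\log2+\cE_v).
\end{equation}

We next truncate the poles of $R$. Let $W$ be the periodization on $E_a$ of $\log^+\big(1/(2N|\zeta|)\big)$, so that $\int W\,dm=\pi/(8N^2)$. Then $\Delta(\lambda-W)=m-\nu$, where $\nu$ is the uniform measure on the circle $|\zeta|=1/(2N)$. The function $\lambda+\log|\zeta|-\frac\pi2|\zeta|^2$ is superharmonic on $\C$. Hence
\[D(\lambda-W)=\int(\lambda-W)\,d(\nu-m)\le c_a+\log2N+\frac\pi{4N^2}.\]
Define $\tilde R_a$ by replacing $\lambda(2P)$ with $(\lambda-W)(2P)$ in $R_a$. Then $D(\tilde R_a)=2D(\lambda-W)$. Define $\tilde R_b$ likewise. With $U=U_b-U_a$, we have
\[R=\tfrac12\log\big(\tfrac12e^{2R_a+2U}+\tfrac12e^{2R_b-2U}\big)-\tfrac12\cE_v.\]
Let $\tilde R\le R$ be the same expression in $\tilde R_a$ and $\tilde R_b$. Its gradient is a convex combination of those of $\tilde R_a+U$ and $\tilde R_b-U$. Since $D(U)=2\cE_v$, we get
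\[\tfrac14D(\tilde R)\le\tfrac12D(\tilde R_a)+\tfrac12D(\tilde R_b)+D(U)\le c_a+c_b+2\log2N+\frac\pi{2N^2}+2\cE_v.\]
Convexity also gives $(R-\tilde R)\mu\le\frac12(R_a-\tilde R_a)\mu_a+\frac12(R_b-\tilde R_b)\mu_b$. As $\rho\le4N^2\mu$, it follows that $\int(R-\tilde R)\,d\rho\le\pi/2$. Finally,
\[\int\tilde R\,d(\rho-N\mu)\le\|\rho-N\mu\|^2+\tfrac14D(\tilde R).\]
For $N\ge7$ we have $2\log2+\frac\pi2+\frac\pi{2N^2}\le3$, so
\begin{equation}\label{eq:fluct}
\int R\,d\rho\le N\int R\,d\mu+\|\rho-N\mu\|^2+c_a+c_b+2\log N+3+2\cE_v.
\end{equation}

Combining \eqref{eq:Sv}, \eqref{eq:Onsager}, \eqref{eq:HLS}, \eqref{eq:meanR} and \eqref{eq:fluct}, we obtain
\[S_v\ge\Big(N-2-\frac4N\Big)\cE_v-\log(8\pi eN)-\frac{4\log N+7}N-\Big(1+\frac2N\Big)(c_a+c_b)-\frac{\ell_a+\ell_b}{2N}.\]
By \eqref{eq:Robin}, $c_a+c_b\le(\ell_a+\ell_b)/6-X$ with $X=\log4\pi+\frac12\log(\ell_a\ell_b)-0.018$. Since $X>3.5$, the term $2X/N$ absorbs $7/N$. The proposition follows, as $\log(2e)+0.018<1.712$.
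\end{proof}

\subsection{Points of small height}

\begin{theo}\label{th:small}
For all $L_a\ne L_b$ over $\Qbar$, we have
\[\sharp\{x\in\P^1(\Qbar):\ h_a(x)+h_b(x)\le10^{-4}\}\le210.\]
\end{theo}
\begin{proof}
Suppose that there are $211$ such points. Apply Lemma \ref{lem:quotient} until the pair is reduced, and let $d\in\{1,2,4\}$ be the degree of the total quotient map. The reduced pair, which we again call $(a,b)$, has $n\le4/d$. It has a set $F$ of $N$ points with $h_a+h_b\le d\cdot10^{-4}$, where $N=211$, $106$ or $53$ for $d=1$, $2$ or $4$. By \eqref{eq:heights},
\[\sum_vN_vS_v\le0.042.\]

We construct numbers $X_v$ with $(N-2-\frac4N)\cE\ge\sum_vN_vX_v$ and
\begin{equation}\label{eq:goal}
X_v\ge\beta_v(\ell)\quad(v\text{ finite}),\qquad X_v\ge\beta_v(\ell)+0.08\quad(v\text{ archimedean}).
\end{equation}
Here $\ell$ stands for $\ell_a$ if $d=1$ and $v$ is archimedean, and for $\ell_b$ otherwise. The same construction applies with $a$ and $b$ exchanged. Averaging the two and using Proposition \ref{prop:count} gives $\sum_vN_vS_v\ge0.08$, a contradiction.

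\medskip
$\bullet$ Suppose that $d=1$. Put
\[X_v=32.9\,\cE_v+22\,\Lambda_v+11\log|2|_v.\]
By \eqref{eq:Lambda} and the product formula, $\sum_vN_vX_v\le208.9\,\cE\le(N-2-\frac4N)\cE$. At a finite place, Proposition \ref{prop:key} with $k=4$ gives $X_v\ge\frac{11}{32}\ell$, while $\beta_v(\ell)\le0.3413\,\ell$.

At an archimedean place, $11\log2-\beta_v(\ell)\ge\Phi_0(\ell):=\log\ell-0.3413\,\ell+0.459$. The function $\Phi_0$ is concave and exceeds $0.3$ at $2.72$ and at $5$. This settles the case $\ell\le5$.

For $\ell\ge5$, we use \eqref{eq:Lambda}, Proposition \ref{prop:cylinder} and H\"older's inequality:
\begin{align*}
32.9\,\cE_v+22\,\Lambda_v&\ge\frac18\sum_i\big(32.9\,e_v(T_i)+176\,r_v(T_i)\big)\\
&\ge\frac38\Big(\sqrt{\tfrac{24}{32.9}}+\sqrt{\tfrac6{176}}\Big)^{-2}\frac{(\ell-4)^3}{\ell^2}\ge0.3475\,\frac{(\ell-4)^3}{\ell^2}.
\end{align*}
Adding $\Phi_0$, we get
\[X_v-\beta_v(\ell)\ge\Phi(\ell):=0.0062\,\ell+\log\ell-3.711+\frac{16.68}\ell-\frac{22.24}{\ell^2}.\]
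The polynomial $\ell^3\Phi'(\ell)=0.0062\,\ell^3+\ell^2-16.68\,\ell+44.48$ is convex, negative at $5$ and $12$, and positive at $12.2$. So $\Phi$ attains its minimum on $[5,\infty)$ in $[12,12.2]$, where $|\Phi'|<0.001$. Since $\Phi(12)>0.083$, we obtain \eqref{eq:goal}.

\medskip
$\bullet$ Suppose that $d\in\{2,4\}$. Put $k=4/d$ and
\[X_v=6k\,\Lambda_v+12\log|2|_v.\]
Then $\sum_vN_vX_v\le48k\,\cE\le(N-2-\frac4N)\cE$. Proposition \ref{prop:key} gives $X_v\ge\frac34\ell$ at all places, which is enough at the finite ones. At an archimedean place we also have $X_v\ge12\log2>8.31$, while
\[\beta_v(\ell)\le0.365\,\ell-\log\ell+6.56.\]
The right side is convex and less than $8.21$ at $\ell=2.72$ and at $\ell=16\log2$. Beyond the latter point, where $\frac34\ell=12\log2$, it grows more slowly than $\frac34\ell$. This proves \eqref{eq:goal}.
\end{proof}

\begin{coro}\label{cor:BFT}
Let $(E_a,\pi_a)$ and $(E_b,\pi_b)$ be elliptic curves with standard projections over an algebraically closed field of characteristic $0$. If $A\ne B$, then $\pi_a(E_a[\infty])\cap\pi_b(E_b[\infty])$ has at most $210$ elements.
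\end{coro}
\begin{proof}
Suppose that there are $211$ common points, and choose $M$ such that they all lie in $\pi_a(E_a[M])\cap\pi_b(E_b[M])$. Consider the configurations formed by two different ordered branch sets and $211$ distinct points satisfying this condition. They form a constructible set defined over $\Q$. It is nonempty, so it has a point over $\Qbar$. Images of torsion points have canonical height $0$, and this contradicts Theorem \ref{th:small}.
\end{proof}

\begin{thebibliography}{HHM}

\bibitem[AD]{AD} F.~Amoroso, S.~David, \emph{Minoration de la hauteur normalis\'ee dans un tore}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[BR]{BR} M.~Baker, R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Amer. Math. Soc., 2010.

\bibitem[BFT]{BFT} F.~Bogomolov, H.~Fu, Yu.~Tschinkel, \emph{Torsion of elliptic curves and unlikely intersections}, arXiv:1706.01586.

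\bibitem[BBH]{BBH} C.~B\"ohning, H.-C.~Graf von Bothmer, D.~Hubbard, \emph{Explicit bounds on common projective torsion points of elliptic curves}, arXiv:2412.20174.

\bibitem[CL]{CL} E.~Carlen, M.~Loss, \emph{Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$}, Geom. Funct. Anal. 2 (1992).

\bibitem[dJ]{dJ} R.~de Jong, \emph{N\'eron--Tate heights of cycles on jacobians}, J. Algebraic Geom. 27 (2018).

\bibitem[DKY]{DKY} L.~DeMarco, H.~Krieger, H.~Ye, \emph{Uniform Manin--Mumford for a family of genus 2 curves}, Ann. of Math. 191 (2020).

\bibitem[DM1]{DM1} L.~DeMarco, N.~M.~Mavraki, \emph{Dynamics on $\P^1$: preperiodic points and pairwise stability}, Compos. Math. 160 (2024).

\bibitem[DM2]{DM2} L.~DeMarco, N.~M.~Mavraki, \emph{Dynamical relations on $\P^1$, higher bifurcations, and arithmetic bigness}, arXiv:2610.40147.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).

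\bibitem[FRL]{FRL} C.~Favre, J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).

\bibitem[FS]{FS} H.~Fu, M.~Stoll, \emph{Elliptic curves with common torsion $x$-coordinates and hyperelliptic torsion packets}, arXiv:1912.09766.

\bibitem[Gal]{Gal} A.~Galateau, \emph{Le probl\`eme de Bogomolov effectif sur les vari\'et\'es ab\'eliennes}, Algebra Number Theory 4 (2010).

\bibitem[GGK]{GGK} Z.~Gao, T.~Ge, L.~K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem[Gau]{Gau} T.~Gauthier, \emph{H\"older estimates and uniformity in arithmetic dynamics}, arXiv:2407.13275.

\bibitem[GY]{GY} C.~Gong, J.~W.~Yap, \emph{Non-Archimedean rigidity and uniformity for common preperiodic points}, arXiv:2607.19252.

\bibitem[GR]{GR} B.~Gustafsson, J.~Roos, \emph{Partial balayage on Riemannian manifolds}, arXiv:1605.03102.

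\bibitem[HHM]{HHM} H.~Howards, M.~Hutchings, F.~Morgan, \emph{The isoperimetric problem on surfaces}, Amer. Math. Monthly 106 (1999).

\bibitem[Hr]{Hr} P.~Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. 107 (1985).

\bibitem[JY]{JY} Z.~Ji, J.~W.~Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\P^1)^n$}, arXiv:2610.40152.

\bibitem[KS]{KS} D.~Kinderlehrer, G.~Stampacchia, \emph{An introduction to variational inequalities and their applications}, Academic Press, 1980.

\bibitem[LSW]{LSW} N.~Looper, J.~Silverman, R.~Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.04593.

\bibitem[MB]{MB} L.~Moret-Bailly, \emph{M\'etriques permises}, Ast\'erisque 127 (1985).

\bibitem[Pi]{Pi} B.~Pioline, \emph{A theta lift representation for the Kawazumi--Zhang and Faltings invariants of genus-two Riemann surfaces}, J. Number Theory 163 (2016).

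\bibitem[Po]{Po} J.~Poineau, \emph{Dynamique analytique sur $\Z$. II: \'Ecart uniforme entre Latt\`es et conjecture de Bogomolov-Fu-Tschinkel}, arXiv:2207.01574.

\bibitem[Th]{Th} A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Universit\'e de Rennes 1, 2005.

\bibitem[YYZ]{YYZ} J.~Yu, X.~Yuan, S.~Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem[YZ]{YZ} X.~Yuan, S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem[Zh1]{Zh1} S.-W.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\bibitem[Zh2]{Zh2} S.-W.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).

\end{thebibliography}

\end{document}
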